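# Order by disorder in the triangular Ising antiferromagnet in a weak transverse field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently weak transverse field orders the ground state of the spin-1/2 Ising antiferromagnet on the triangular lattice. All infinite-volume limits of the periodic ground states have long-range order at the three-sublattice wave vector, in a local observable that is odd under spin reversal. There are therefore at least six symmetry-related ground states. The proof uses reflection positivity in three families of mirrors to show that the height function of the model is rigid.

---

The Ising antiferromagnet on the triangular lattice is the oldest example of geometric frustration. Its ground states have extensive entropy, and their average has no long-range order [1]. Fluctuations can select an ordered state from such a family, an effect known as order by disorder [2]. Moessner, Sondhi and Chandra [3] predicted that a transverse field does this, however weak it is. Their argument rests on a Landau theory [4] and on a mapping to a fluctuating surface [5]. Simulations find three-sublattice order up to a field of about 1.65 in units of the exchange [6], and the model is used to describe the magnet TmMgGaO₄ [7].

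To our knowledge, order has not been proved at any value of the field. Quantum Pirogov–Sinai theory [8] needs finitely many dominant classical configurations. Here first-order perturbation theory leads instead to a purely kinetic quantum dimer model, which has no small parameter. The closest result is that of Giuliani and Lieb [9], who prove columnar order for quantum dimers when the potential energy already selects the crystal and the kinetic term is small. Order by disorder has also been established for certain models with classical or very large spins [10]. The infrared bounds that give Néel order [11] rely on an exchange energy that resists slow distortions, and here the exchange energy does not.

In this letter we prove order for all sufficiently weak fields. We start from the idea of Lieb and Schupp [12]: even under frustration, a mirror symmetry can make the ground state a positive matrix, and this limits the response of quantities located on the mirror. We derive such a limit for every local function of the spins that is odd under a mirror. Three mirror directions then control the large-scale fluctuations of the surface, and a rigid surface must break translation symmetry.

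Let $e_1=(1,0)$, $e_2$, $e_3$ be unit vectors at $120^\circ$ to one another. They generate the lattice. The vectors $a_1=e_2-e_3$, $a_2=e_3-e_1$, $a_3=e_1-e_2$ generate one of its three sublattices. A *row* is a line of sites parallel to some $e_i$, and a *strip* is the set of triangles between two adjacent rows. The rows are our mirrors. With Pauli matrices $X,Y,Z$, the hamiltonian is

$$H=\sum_{\langle x,y\rangle}Z_xZ_y-\Gamma\sum_xX_x=2\sum_tD_t-\Gamma\sum_xX_x+\text{const}. \tag{1}$$

Here $D_t$ projects on the configurations in which the three spins of the triangle $t$ agree. Such a triangle is called a *defect*.

Take periods $Le_1$ and $Le_2$, with $L$ a multiple of 6. By the Perron–Frobenius theorem the ground state $\psi$ is unique and positive in the $Z$ basis. Let $E_0$ be its energy and $\hat H=H-E_0$. Let $\omega$ be any limit point of these ground states as $L\to\infty$, and put $Q=(4\pi/3,0)$. Our result is the following.

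*There is a $\Gamma_0>0$ with this property. For each $0<\Gamma\le\Gamma_0$ there is a function $O_0$ of finitely many $Z$'s, of modulus one and odd under reversal of all spins, whose translates $O_x$ satisfy*

$$\bigl|\,\omega(O_x^*O_y)-e^{-iQ\cdot(y-x)}\bigr|\le\tfrac12\qquad\text{for all }x,y. \tag{2}$$

The observable $O_x$ is $Z_x$ times a local phase factor, given in (15). We shall first establish reflection positivity of $\omega$, and from it a bound on time averages and an infrared bound. We then show that defects are rare, construct the surface, and prove that it is rigid. Throughout, $\Gamma\le1$. Constants $C$ are absolute, while constants $C_\Gamma$ may depend on $\Gamma$.

Expanding $e^{-\beta H}$ in the field gives a probability measure on histories $\sigma_x(\tau)=\pm1$. Each jump has weight $\Gamma\,d\tau$, and a history has the additional weight $\exp(-\int\sum\sigma_x\sigma_y\,d\tau)$. As $\beta\to\infty$ this becomes a stationary Markov process with correlations $\langle\psi|Z_xe^{-\tau\hat H}Z_y\cdots|\psi\rangle$.

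A *Gibbs measure* is a measure on histories of the infinite lattice that has these conditional weights in every bounded space-time region. A function is *local* if it depends only on such a region. All our measures have uniformly bounded local densities with respect to independently jumping spins. They are therefore compact for convergence on bounded local functions. Passing to a subsequence, we regard $\omega$ as a Gibbs measure. It is invariant under lattice symmetries and time translations, and $\|\cdot\|$ denotes its $L^2$ norm.

Consider for a moment the rectangular torus with periods $Le_1$ and $La_1$. The reflection $\theta$ in a horizontal row fixes two rows, which cut this torus in half. For each configuration of these rows, a state is a matrix $c$ between the halves, and the replacement $c\to|c|$ of [12] does not raise the energy. In terms of histories this positivity is immediate: given the histories on the two rows, the halves are independent and identically distributed. Hence

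$$\langle A\,\theta A\rangle\ge0 \tag{3}$$

for every real bounded local $A$ that depends only on the mirror row and one side of it.

We need (3) in all three directions, and no torus provides that. As in [13], we get around this by passing to the free energy per site. The extra ingredient is that *a Gibbs measure is determined by its restriction to two adjacent rows.*

To see this, suppose that the joint law of the rows $0,\dots,k$ is known, with $k\ge1$. Choose sites $y_1,\dots,y_m$ in row $k$ and disjoint time intervals $I_1,\dots,I_m$. Let $\varphi$ reverse each $\sigma_{y_i}$ during $I_i$. This creates $2m$ jumps and multiplies the weight by

$$R=\Gamma^{2m}\exp\Bigl(2\sum_i\int_{I_i}\sigma_{y_i}\sum_{z\sim y_i}\sigma_z\,d\tau\Bigr).$$

Let $g$ be a test function of the intervals and of the known rows. Sum $g$ over all choices of intervals whose endpoints are jumps of the respective spins. By the Mecke formula for Poisson processes, the expectation of this sum equals the integral of $\langle R\,g\circ\varphi\rangle$ over the endpoints.

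The first expression is known, and hence so is the conditional expectation of $R$ given the known rows. This holds for almost all endpoints, and by continuity for all. The only unknown quantities in $R$ are the sums $\sigma_a+\sigma_{a+1}$ of adjacent spins in row $k+1$. Differentiating at zero interval lengths gives all their conditional moments, and so their conditional law.

These sums determine the row. Almost surely every spin jumps and no two spins jump together. A jump of $\sigma_a$, with its sign, is thus recognized as a common jump of $\sigma_{a-1}+\sigma_a$ and $\sigma_a+\sigma_{a+1}$. Induction in both directions proves the claim.

Now let $f$ be a real bounded local function of the horizontal rows 0 and 1. Let $F$ be the sum of its images under the group generated by horizontal translations and reflections in horizontal rows, integrated over time translations. Let $p(s)$ be the limit of $\log\langle e^{sF}\rangle$ divided by $\beta$ times the number of sites. Cutting space-time into large boxes changes the logarithm only by surface terms. So $p(s)$ exists, and it is the same for our tori, with $\beta\to\infty$ first, as for the rectangular tori with $\beta=L$.

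On our tori, Jensen's inequality gives $p(s)\ge s\,\omega(f)$. On the rectangular tori, the measures reweighted by $e^{sF}$ still satisfy (3) for every horizontal row. Convexity in $s$ gives $p(s)\le s\,\mu_s(f)$ for any limit $\mu_s$ of these measures.

As $s\downarrow0$ we obtain a Gibbs measure $\mu$ with $\mu(f)\ge\omega(f)$, which is invariant under the horizontal mirrors and satisfies (3) for them. The Gibbs measures with these two mirror properties form a compact convex set. Since $f$ was arbitrary, the Hahn–Banach theorem shows that one of them agrees with $\omega$ on rows 0 and 1 (compare [14]). That measure is then $\omega$ itself. By rotation symmetry, *$\omega$ satisfies (3) for every row in all three directions.* We write $(A,B)=\omega(A\,\theta B)$ for the resulting positive form.

Our next result is that a quantity odd under a mirror has no static part. Write $\bar G=T^{-1}\int_0^TG(\tau)\,d\tau$, with $T\ge1$. Let $G$ be a real function of the spins at one time within distance $\ell\ge1$ of a site on a mirror, with $|G|\le1$ and $\theta G=-G$. Then

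$$\|\bar G\|\le e^{C_\Gamma N^3}\,T^{-1/(2N+2)},\qquad N=\lceil e^{C\ell}\rceil. \tag{4}$$

The proof is to approximate $\bar G$ by a function that lives on one side of the mirror. Let the mirror be row 0, and work on a large torus. A *word* is a product of factors $\hat H$ and $Z_y$, with $y$ in rows 0 and 1. An operator has *size* at most $N$ if it is a linear combination of words of length at most $N$, with absolute coefficients summing to at most $(2/\Gamma)^N$.

Commutators with $H$ reach further rows, as in quantum control theory [15]. We have

$$Y_y=\frac{[H,Z_y]}{2i\Gamma},\qquad X_y=-iY_yZ_y,\qquad \sum_{z\sim y}Z_z=\frac{Y_y[H,X_y]}{2i}.$$

From the $Z$'s of two adjacent rows we thus obtain the sums $U_a=Z_a+Z_{a+1}$ in the next row. Then

$$X_a=\frac{[U_{a-1},[H,U_a]]}{4\Gamma},\qquad Z_a=\frac{U_a-X_aU_aX_a}{2}.$$

Each new row multiplies the size by at most an absolute constant. Expanding $G$ in at most $2^{C\ell^2}$ monomials, we find that it has size at most $N$. The expansion does not depend on $L$.

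In each word replace $\hat H$ by $H_\eta=(1-e^{-\eta\hat H})/\eta$, with $0<\eta\le1$, and call the resulting operator $G_\eta$. To estimate the error, use the norms $\|v\|_m=\|(1+\hat H)^mv\|$. The $k$-fold commutator of $H$ with $Z_y$ has norm at most $(Ck)^k$, so $\|Z_yv\|_m\le(Cm)^m\|v\|_m$. Moreover,

$$0\le H_\eta\le\hat H,\qquad 0\le\hat H-H_\eta\le\eta\hat H^2,\qquad \|\psi\|_m=1.$$

Replacing one factor at a time gives $\|(G_\eta-G)\psi\|\le\eta\,e^{C_\Gamma N^3}$.

A product of $Z_y$'s and semigroups, applied to $\psi$, equals $\psi$ times the conditional expectation of a product of spins $\sigma_y(\tau)$ given $\sigma(0)$. So there is a function $f$ of rows 0 and 1, during the times $[0,N\eta]$, with

$$|f|\le(4/\Gamma\eta)^N,\qquad \bigl\|\mathbb E[f\,|\,\sigma(0)]-G\bigr\|\le\eta\,e^{C_\Gamma N^3}.$$

We may take $f$ real. By the Markov property, time translates of $f-\mathbb E[f|\sigma(0)]$ are orthogonal when they are more than $N\eta$ apart. Hence

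$$\|\bar G-\bar f\|\le\eta\,e^{C_\Gamma N^3}+(4/\Gamma\eta)^N\sqrt{2N/T}. \tag{5}$$

This bound is uniform in $L$, so it holds in $\omega$. Since $\bar f$ lives on one side of the mirror, (3) and $\theta\bar G=-\bar G$ give

$$\sqrt2\,\|\bar f\|\le\|\bar f+\theta\bar f\|\le2\|\bar f-\bar G\|.$$

Thus $\|\bar G\|\le3\|\bar G-\bar f\|$. The choice $\eta=T^{-1/(2N+2)}$ in (5) proves (4).

Positivity also makes odd quantities on different mirrors almost orthogonal. Number the rows of one direction. Let $F_j$ be real, bounded and local, odd under reflection in row $j$, and dependent only on the rows within $w$ of $j$. Then every finite sum satisfies

$$\Bigl\|\sum_jF_j\Bigr\|^2\le6w\sum_j\|F_j\|^2. \tag{6}$$

It suffices to prove this with constant 3 for each residue class of $j$ modulo $2w$. Number the members of one class consecutively. Let $v_k$ be the perpendicular translate of the $k$th member that lies just below a fixed mirror, within $2w$ rows of it. Let $S$ be the translation by $2w$ rows away from that mirror. For the form $(\cdot,\cdot)$, the operator $S$ is self-adjoint. It is positive by (3), and it is a contraction because $(A,S^nA)$ stays bounded. Oddness gives

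$$\omega(F_kF_l)=-(v_k,S^{\,l-k-1}v_l)\qquad(k<l).$$

For $0\le\lambda<1$, the matrix with off-diagonal entries $-\lambda^{|k-l|-1}$ and zero diagonal has Fourier symbol $-2\,\mathrm{Re}\,[e^{iq}/(1-\lambda e^{iq})]\le2$. The resulting matrix inequality extends to $\lambda=1$. By the spectral theorem, the cross terms sum to at most $2\sum(v_k,v_k)\le2\sum\|F_k\|^2$. This proves (6).

We now use mirrors that are not perpendicular to one another, as is done in [16]. A *form* is an antisymmetric function on oriented bonds. Let $p$ be a form that is determined by the spins within distance $w-1$ of the bond and is covariant under translations and row reflections. Set

$$G^1_x(p)=p(x,x+e_2)-p(x,x+e_3),$$

and define $G^2_x$ and $G^3_x$ cyclically. Then $G^i_x$ is odd under the mirror through $x$ parallel to $e_i$, and $G^1_x+G^2_x+G^3_x=0$. For finitely many real coefficients $b_x$ we claim that

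$$\Bigl\|\sum_xb_x\bar G^i_x(p)\Bigr\|\le Cw\Bigl(\sum_xb_x^2\Bigr)^{1/2}\,\|\bar G^1_0(p)\|. \tag{7}$$

Take $i=1$, and apply (6) to the sums over horizontal rows. Within one such row, substitute $G^1=-G^2-G^3$. Different sites of the row lie on different mirrors of direction 2, and likewise of direction 3. Applying (6) to each of these two sums gives (7), which is our infrared bound.

Up to this point the field need not be weak. We use its weakness to show that defects are rare. Put $\kappa=\Gamma^{-1/2}$ and divide time into closed slots of length $\kappa$. A *cell* is a pair consisting of a triangle and a slot. It is *bad* if, during the slot, the triangle is a defect at some time or one of its spins jumps. We shall prove that for every finite set $\mathcal A$ of cells,

$$\omega(\text{all cells of }\mathcal A\text{ are bad})\le\zeta^{|\mathcal A|},\qquad \zeta=e^3\Gamma^{1/12}. \tag{8}$$

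First we prove a version with a boundary term. For a set $A$ of triangles with vertex set $V$, let

$$H_A=H-2\sum_{t\in A}D_t-(\kappa-1)\Gamma\sum_{x\in V}X_x.$$

Drop the constant in (1), and let $H'$ consist of the terms of $H$ that do not touch $V$. Then $H_A\ge H'-3\kappa\Gamma|A|$. As a trial state for $H$, take the ground state of $H'$ together with a defect-free classical configuration on $V$. This gives

$$H_A\ge E_0-3\kappa\Gamma|A|-C|\partial A|,$$

where $|\partial A|$ counts the boundary bonds of $A$.

In each slot, replace $H$ by $H_A$, where $A$ is the section of $\mathcal A$ in that slot. This multiplies the weight of a history by $\kappa$ for each jump in $V$, and by $e^{2\kappa}$ for each cell of $\mathcal A$ that is a defect throughout. All other factors are at least one. A jump affects six cells, so the total factor is at least $\kappa^{|\mathcal A|/6}$ when all of $\mathcal A$ is bad. Bounding each semigroup by its norm, we obtain

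$$\omega(\mathcal A\text{ bad})\le\zeta^{|\mathcal A|}e^{C\kappa|\partial\mathcal A|}, \tag{9}$$

where $|\partial\mathcal A|$ is summed over the slots.

Reflections remove the boundary term. For a finite set $P$ of cells in one strip, let $P_n$ be the union of $n$ successive mirror images of $P$, and put $q(P)=\limsup_n\omega(P_n\text{ bad})^{1/n}$. The multiple reflection bound [17] states that

$$\omega(\mathcal A\text{ bad})\le\prod q(P), \tag{10}$$

where the product is over the parts $P$ of $\mathcal A$ in the strips of one direction.

For completeness, let $\alpha_n$ be the expectation of the product of three factors: a bounded one-sided function $B$, the indicator that an adjacent $P_{2n}$ is bad, and the mirror image of $B$ at the far end. The Schwarz inequality gives $\alpha_n^2\le\alpha_0\alpha_{2n}$, and iterating gives $\alpha_1\le q(P)^2\alpha_0$. Adjoining a strip therefore multiplies $(B,B)^{1/2}$ by at most $q(P)$, and (10) follows.

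Let $P$ lie in a horizontal strip. Horizontal mirrors preserve the horizontal coordinate of the center of a triangle. Along an oblique strip, each value of this coordinate occurs twice in succession. So, apart from a number bounded in $n$, the $n/2$ oblique strips that meet $P_n$ cut it in copies of one set $P'$. This set is obtained from $P$ by doubling the length of every run of consecutive triangles. Applying (10) in the oblique direction gives $q(P)\le q(P')^{1/2}$.

After $k$ such steps we have $2^k|P|$ cells in at most $|P|$ runs. Their $n$ mirror images have boundary at most $C(n+2^k)|P|$. By (9),

$$q(P)\le\zeta^{|P|}\exp(C\kappa|P|2^{-k}).$$

Letting $k\to\infty$ and using (10) proves (8). From now on $\zeta$ is smaller than a suitable absolute constant.

We turn to the surface. Following [5], define the form $j$ by setting $j(x,x+e_i)=1$ if the two spins differ and $j(x,x+e_i)=-2$ if they agree. It is covariant, and for neighboring sites

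$$e^{i\pi j(x,y)/3}=\sigma_x\sigma_y\,e^{iQ\cdot(y-x)}. \tag{11}$$

The circulation of $j$ is $\pm6$ around a defect and zero around any other triangle. Without defects, $j$ would be the gradient of a height. We must correct it by a nearly local function of the spins at time 0.

Call two cells adjacent if they share a bond in the same slot, or are the same triangle in consecutive slots. By (8), the clusters of bad cells are finite, with exponentially small tails. The total circulation carried by a cluster is constant in time. Indeed, a jump affects six connected bad cells and preserves their total circulation, and a defect at the end of a slot is bad in both slots. Since the cluster is finite, this total is zero.

Let $\mathcal S$ be the set of bonds of the triangles in the spatial projections of the clusters that meet the slot $[0,\kappa]$. Each projection is connected, so we can cancel the circulations along a spanning tree of it. This gives a form $\rho^*$, supported in $\mathcal S$, with the same circulations as $j$ at time 0.

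The form $\rho^*$ depends on the history, so we use it only for comparison, as in the analysis of minimum-weight decoding [18]. Call two bonds adjacent if they belong to a common triangle. A finite connected set of bonds is *heavy* if at least half of it lies in $\mathcal S$. Let $\mathcal B$ be the union of all heavy sets. For a bond $b$ and $\ell\ge0$ we have

$$\omega\bigl(b\in\mathcal B\text{ and its component reaches }\ell\text{ steps from }b\bigr)\le(C\zeta)^{(\ell+1)/12}. \tag{12}$$

To prove this, take a shortest chain of heavy sets that starts at $b$ and reaches that distance. No bond is in more than two of them. Their union is therefore a connected set of $m\ge\ell+1$ bonds, at least $m/4$ of which lie in $\mathcal S$. The clusters responsible for these bonds contain $M\ge m/12$ bad cells in all.

Now take the at most $2m$ triangles that contain the $m$ bonds, placed in the slot $[0,\kappa]$. Join each cluster to them by a segment in the time direction, no longer than the cluster itself. The result is a connected set of at most $26M$ cells that contains a fixed cell. There are at most $C^M$ such sets with $M$ marked cells. Summing (8) over $M$ gives (12).

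For $\ell\ge1$, consider the triangles that contain a bond within $\ell$ steps of $b$. A *repair* is a form on their bonds with the same circulation as $j$ around each of them. It is *minimal* if its support has as few bonds as possible. The support of a minimal repair contains no cycle of the dual graph, where the exterior counts as one vertex. So there are finitely many minimal repairs, with values in $6\mathbb Z$ bounded by $C\ell^2$. Let $\rho_\ell(b)$ be their average value on $b$, and put $\rho_0=0$. The forms $\rho_\ell$ are local, covariant, and unchanged by spin reversal.

Every minimal repair is supported in $\mathcal B$. To see this, restrict $\rho^*$ to the bonds under consideration and take a component of the union of the two supports. Replacing the repair by $\rho^*$ on this component gives another repair, so by minimality the component is heavy.

Suppose now that the component $K$ of $b$ in $\mathcal B$ does not reach $\ell$ steps from $b$. All triangles that meet $K$ are then constrained, and none of them meets another component. The minimization on $K$ thus separates from the rest and does not depend on $\ell$. It follows that $\rho_\ell(b)$ eventually equals a limit $\rho(b)$, and that $\rho_\ell(b)\ne\rho(b)$ only on the event in (12). The form $j-\rho$ has no circulation, so it is the gradient of a height $h$, defined up to a constant.

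On each component $K$, the form $\rho$ differs from a minimal solution, with values in $6\mathbb Z$, by a form without circulation. That form is the gradient of a function vanishing outside any disc that contains $K$. Call a site *free* if its distance from every component $K$ exceeds $\operatorname{diam}K+2$. By (12), the probability that a given site is not free tends to zero with $\Gamma$. By (11), any two free sites satisfy

$$e^{i\pi(h(y)-h(x))/3}=\sigma_x\sigma_y\,e^{iQ\cdot(y-x)}. \tag{13}$$

We can now show that $h$ is rigid. Define sublattice block averages

$$A_r(x)=r^{-2}\sum_{0\le u,v<r}h(x+ua_1+va_2).$$

Let $\delta(r)$ be the largest norm of a difference $\Delta=A_r(x+ma_i)-A_r(x)$, with $i\in\{1,2\}$ and $0\le m\le r$. We shall prove that

$$\sum_{k\ge0}\delta(2^k)<\infty. \tag{14}$$

Each $G^i_z(j-\rho)$ is a difference of $h$ along $a_i$. Hence $\Delta=\sum_zb_zG^i_z(j-\rho)$, with at most $2r^2$ coefficients, each satisfying $|b_z|\le1/r$. Let $\Delta'$ be the same expression with $\rho_n$ in place of $\rho$, where $n=\lceil(\log r)^2\rceil$. By (12), $\|\Delta-\Delta'\|$ decays faster than any power of $r$.

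The function $\Delta'$ changes slowly in time. Let $\sigma^y$ be the configuration $\sigma$ with the spin at $y$ reversed. On the torus,

$$\|\Delta'(\tau)-\Delta'(0)\|^2\le2\tau\langle\psi|\Delta'\hat H\Delta'|\psi\rangle=\tau\Gamma\sum_{y,\sigma}\psi(\sigma)\psi(\sigma^y)\bigl(\Delta'(\sigma^y)-\Delta'(\sigma)\bigr)^2.$$

Only $Cr^2$ sites $y$ contribute. The reversal changes $j-\rho_n$ only within distance $Cn$ of $y$, and by at most $Cn^2$ on each bond.

Suppose that $j-\rho_n$ has no circulation in that neighborhood, both in $\sigma$ and in $\sigma^y$. The change is then the gradient of a function bounded by $Cn^3$ and supported on $Cn^2$ sites. So $\Delta'$ changes by at most $Cn^5r^{-2}$.

By the Schwarz inequality, the remaining configurations have total weight at most twice the square root of the probability of a circulation in that neighborhood. This is a local event. As $L\to\infty$, (12) makes its probability smaller than any power of $r$. Averaging over the time $T=r$ therefore gives $\|\Delta-\bar\Delta'\|\le Cr^{-1/3}$.

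To estimate $\bar\Delta'$, write $j-\rho_n=\sum_{\ell=0}^np_\ell$, where $p_0=j$ and $p_\ell=\rho_{\ell-1}-\rho_\ell$. The form $p_\ell$ has range at most $C(\ell+1)$ and is bounded by $C(\ell+1)^2$. By (12), it is nonzero on a given bond with probability at most $(C\zeta)^{\ell/12}$. Apply (7) to each $p_\ell$, and bound the right side either by this probability or by (4). With $N_\ell=\lceil e^{C(\ell+1)}\rceil$ we obtain

$$\delta(r)\le Cr^{-1/3}+C\sum_{\ell\ge0}(\ell+1)^3\min\Bigl\{(C\zeta)^{\ell/24},\;e^{C_\Gamma N_\ell^3}\,r^{-1/(2N_\ell+2)}\Bigr\}.$$

Sum over $r=2^k$. The first entry of the minimum is the smaller one for at most $C_\Gamma N_\ell^4$ values of $k$, after which the second decays geometrically. So the $\ell$th minimum sums to at most $C_\Gamma N_\ell^4(C\zeta)^{\ell/24}$. The growth rate of $N_\ell$ does not depend on $\Gamma$. The sum over $\ell$ therefore converges once $\zeta$ is below an absolute constant, and (14) follows.

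A block of side $2r$ consists of four blocks of side $r$, so $\|A_{2r}(x)-A_r(x)\|\le\delta(r)$. Let $r$ be a power of 2, and let $x$ and $y$ lie on the same sublattice. Enlarge both blocks until their side far exceeds $|x-y|$. This gives

$$\|A_r(x)-A_r(y)\|\le2\sum_{2^k\ge r}\delta(2^k).$$

The average over the three sublattices,

$$\hat h_r(x)=\tfrac13\bigl[A_r(x-e_1)+A_r(x)+A_r(x+e_1)\bigr],$$

then obeys the same bound for all pairs $x,y$. Define

$$O_x=\sigma_x\exp\Bigl(\frac{i\pi}{3}\bigl[\hat h_r(x)-h(x)\bigr]\Bigr). \tag{15}$$

If $x$ and $y$ are free, (13) gives

$$O_x^*O_y=e^{-iQ\cdot(y-x)}\,e^{i\pi(\hat h_r(y)-\hat h_r(x))/3}.$$

Choose $\Gamma_0$ so small that a site is free with probability at least $31/32$. For each $\Gamma\le\Gamma_0$, choose $r$ so large that $\|\hat h_r(y)-\hat h_r(x)\|\le1/8$ for all $x,y$. The left side of (2) is then less than $1/3$.

Finally, the exponent in (15) is a fixed finite linear combination of values of $j-\rho$. Replacing $\rho$ by $\rho_\ell$, with $\ell$ large, changes $O_x$ arbitrarily little in $L^2$ and makes it depend on finitely many spins. The resulting observable has modulus one and is odd under spin reversal. This proves (2).

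The symmetry breaking follows in the usual way. Decompose $\omega$ into states that are ergodic under the sublattice translations. These are again ground states [19]. By (2), the spatial average of $e^{iQ\cdot x}O_x$ is nonzero in some of them. Translations multiply this average by the cube roots of unity, and spin reversal changes its sign. There are thus at least six distinct ground states with the three-sublattice period.

Several questions remain. We have not evaluated $\Gamma_0$, and our estimates would place it far below the critical field found in [6]. The order is proved for the dressed spin (15). We do not prove that the bare spin $Z_x$ has a Bragg peak, and we do not determine the pattern of sublattice magnetizations or the existence of a gap. The range of $O_x$ may grow as $\Gamma\to0$. On the other hand, (3), (4) and (7) did not use the weakness of the field, and they may be useful for other frustrated magnets with three mirror directions.

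---

[1] G. H. Wannier, Phys. Rev. **79**, 357 (1950); J. Stephenson, J. Math. Phys. **5**, 1009 (1964).

[2] J. Villain, R. Bidaux, J.-P. Carton, R. Conte, J. Physique **41**, 1263 (1980).

[3] R. Moessner, S. L. Sondhi, P. Chandra, Phys. Rev. Lett. **84**, 4457 (2000); R. Moessner, S. L. Sondhi, Phys. Rev. B **63**, 224401 (2001).

[4] D. Blankschtein, M. Ma, A. N. Berker, G. S. Grest, C. M. Soukoulis, Phys. Rev. B **29**, 5250 (1984).

[5] H. W. J. Blöte, H. J. Hilhorst, J. Phys. A **15**, L631 (1982); B. Nienhuis, H. J. Hilhorst, H. W. J. Blöte, J. Phys. A **17**, 3559 (1984).

[6] S. V. Isakov, R. Moessner, Phys. Rev. B **68**, 104409 (2003).

[7] H. Li *et al.*, Nature Commun. **11**, 1111 (2020).

[8] C. Borgs, R. Kotecký, D. Ueltschi, Commun. Math. Phys. **181**, 409 (1996); N. Datta, R. Fernández, J. Fröhlich, J. Stat. Phys. **84**, 455 (1996).

[9] A. Giuliani, E. H. Lieb, J. Phys. A **48**, 235203 (2015); arXiv:1502.02254.

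[10] M. Biskup, L. Chayes, S. A. Kivelson, Ann. Henri Poincaré **5**, 1181 (2004); M. Biskup, L. Chayes, S. Starr, Commun. Math. Phys. **269**, 611 (2007).

[11] F. J. Dyson, E. H. Lieb, B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb, B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988); N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer, E. Khalaf, arXiv:2611.03241.

[12] E. H. Lieb, P. Schupp, Phys. Rev. Lett. **83**, 5362 (1999).

[13] R. L. Frank, E. H. Lieb, Phys. Rev. Lett. **107**, 066801 (2011).

[14] R. B. Israel, *Convexity in the Theory of Lattice Gases* (Princeton University Press, 1979).

[15] D. Burgarth, S. Bose, C. Bruder, V. Giovannetti, Phys. Rev. A **79**, 060305(R) (2009).

[16] M. Aizenman, H. Duminil-Copin, Ann. of Math. **194**, 163 (2021).

[17] J. Fröhlich, R. Israel, E. H. Lieb, B. Simon, Commun. Math. Phys. **62**, 1 (1978); J. Glimm, A. Jaffe, *Quantum Physics*, 2nd ed. (Springer, 1987), Chap. 10.

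[18] E. Dennis, A. Kitaev, A. Landahl, J. Preskill, J. Math. Phys. **43**, 4452 (2002); A. A. Kovalev, L. P. Pryadko, Phys. Rev. A **87**, 020304(R) (2013).

[19] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics*, Vols. 1 and 2, 2nd ed. (Springer, 1987 and 1997).
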